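\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\X}{\mathcal X}
\newcommand{\Xb}{\overline{\mathcal X}}
\newcommand{\Gt}{\widetilde{\Gamma}}
\newcommand{\ch}{{\rm ch}}

\begin{document}

\title{Eigenvalues of Dehn twists in linear representations and tautological classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a Dehn twist has an eigenvalue of order $n$ and multiplicity $m$ in a linear representation, over any field, of the mapping class group of a closed surface of genus $g\geq 3$. We prove that $n^{g-2}$ divides $C_gm$, where $C_g$ depends only on the genus. The constant can be omitted when all prime factors of $n$ are regular and larger than $2g+1$. The Weil representations show that the best possible exponent is either $g-2$ or $g-1$. We obtain the same divisibility for the dimension of a projective representation whose multiplier has order $n$. We also give applications to finite index subgroups and to the zeros of the $S$-matrix of a modular category.
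\end{abstract}

\section{Introduction and statements}

In a finite dimensional representation of a mapping class group of genus at least $3$, the eigenvalues of a Dehn twist are roots of unity. This follows from the work of Bridson \cite{Br}, see also Aramayona and Souto \cite{AS} and Button \cite{Bu}. This paper concerns the quantitative form of that statement: how large can the order of such an eigenvalue be, in terms of the dimension?

The usual tool is the determinant. A Dehn twist is a product of commutators within its centralizer, so the order $n$ of an eigenvalue divides its multiplicity. Similar arguments underlie the theorems of Anderson and Moore \cite{AM}, Vafa \cite{Va} and Etingof \cite{Et} on the twists of modular categories. Funar and Pitsch \cite{FP} used the determinant to show that the dimension of a quantum representation is divisible by the order of its central scalar. For Dehn twists this gives a lower bound on the dimension which is linear in $n$, whereas the Weil representations have dimension $n^g$. We close most of this gap by proving a bound of degree $g-2$.

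The determinant corresponds to the first Chern class of a vector bundle attached to the eigenspace, and we use its higher Chern classes instead. The bundle lives on a boundary divisor of the moduli space of stable curves, and its Chern character is determined by the eigenvalue away from the deeper strata. The contribution of these strata is removed by means of Faber's class $\lambda_g\lambda_{g-1}$ \cite{Fa} and its pointed version \cite{BSZ}.

The integrality of Chern classes is a familiar restriction on the rank of a twisted bundle (compare \cite{AW}). The closest use of it on a moduli space that we know is due to Chen \cite{Ch}, who obtained congruences for mapping class group orbits in genus one from roots of the cotangent line.

\subsection{Eigenspaces and central extensions}

We denote by $M_g^r$ the mapping class group of the compact oriented surface of genus $g$ with $r$ boundary components, which are fixed pointwise, and we set $M_g=M_g^0$. The Dehn twist along a simple closed curve $\gamma$ is $T_\gamma$. All representations are finite dimensional. The {\em multiplicity} of an eigenvalue is its multiplicity as a root of the characteristic polynomial.

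\begin{definition}
Let $\Gt$ be a group with a distinguished central element $z$. An {\em $n$-module} of $\Gt$ is a complex representation in which $z$ acts as a scalar of order exactly $n$.
\end{definition}

Let $B_{2j}$ be the Bernoulli numbers. A prime $p$ is {\em exceptional in genus $g$} if $p\leq 2g+1$, or if $p$ divides the numerator of $B_{2j}$ for some $1\leq j\leq g$. There are finitely many such primes. By Kummer's criterion, no regular prime $p>2g+1$ is exceptional.

\subsection{Main results}

\begin{theorem}\label{main}
For every $g\geq 3$ there is a positive integer $C_g$, all of whose prime factors are exceptional in genus $g$, with the following property. Let $\rho$ be a linear representation of $M_g$ over an algebraically closed field, and let $\gamma$ be an essential simple closed curve. If $\rho(T_\gamma)$ has an eigenvalue of order $n$ and multiplicity $m$, then
\[ C_g\, m\equiv 0 \pmod{n^{g-2}}.\]
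In particular $n\leq (C_g\dim\rho)^{1/(g-2)}$.
\end{theorem}

There is a parallel statement for projective representations. The {\em multiplier} of such a representation is its obstruction class in $H^2(M_g,\C^*)$.

\begin{theorem}\label{proj}
Let $g\geq 4$. The constant $C_g$ can be chosen so that, in addition, $n^{g-2}$ divides $C_gd$ whenever $M_g\to PGL(d,\C)$ is a homomorphism whose multiplier has order $n$.
\end{theorem}

At the exceptional primes we have a statement with a smaller exponent and no constant.

\begin{theorem}\label{exact}
In the situation of Theorem \ref{main}, $m$ is divisible by $n^{\lfloor g/3\rfloor}$.
\end{theorem}

For permutation representations we obtain an inequality between the level and the index of a subgroup, which need not be a congruence subgroup.

\begin{corollary}\label{index}
Let $g\geq 3$, let $H\subset M_g$ have finite index, and let $n$ be the least positive integer such that $T_\gamma^n\in H$. Then
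\[ [M_g:H]\geq \max\left(\frac{n^{g-1}}{C_g},\; n^{\lfloor g/3\rfloor+1}\right).\]
\end{corollary}

Consider now a modular category over $\C$, with unitary $S$-matrix $(S_{ab})$, unit object $0$ and twists $\theta_b$. The number $f_a=S_{0a}^{-2}$ is the {\em formal codegree} of the simple object $a$. It is the global dimension divided by the squared dimension of $a$.

\begin{corollary}\label{smatrix}
If $S_{ab}\neq 0$, then the order of $\theta_b$ divides $(f_af_c)^3$, in the ring of algebraic integers, for every simple object $c$. In particular it divides $f_a^6$.
\end{corollary}

Thus, if $f_a$ is prime to $p$, the row of $a$ vanishes at every object whose twist has order divisible by $p$. This is the analogue of the Brauer--Nesbitt theorem on characters of defect zero. Sharper exponents are known in two special cases: for $a=0$ (see \cite{Et}) and for characters of finite groups (see \cite{Wi,WC}).

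\begin{remark}\label{sharp}
We do not determine the optimal exponent in Theorem \ref{main}. The following examples show what remains.
\begin{enumerate}
\item For an odd prime $p$, the Weil representation of $Sp(2g,\Z/p\Z)$ acts on the functions on $(\Z/p\Z)^g$. A suitable transvection acts as multiplication by $\exp(2\pi i\, c x_1^2/p)$, with $c\not\equiv 0$. A non-separating twist therefore has eigenvalues of order $p$ and multiplicity $2p^{g-1}$. So the optimal exponent is $g-2$ or $g-1$.
\item Without a constant, the exponent $g-2$ cannot be raised. Let $M_g$ permute the quadratic forms $q$ of Arf invariant one on the mod $2$ homology. A non-separating twist $T_\gamma$ moves exactly those forms for which $q(\gamma)=0$. It follows that the eigenvalue $-1$ has multiplicity $2^{g-2}(2^{g-1}-1)$. We do not know whether one can take $C_g=1$ in Theorem \ref{main}.
\end{enumerate}
\end{remark}

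\section{Vector bundles attached to eigenspaces}

\subsection{Reduction to complex modules}

The following lemma allows us to work over $\C$ in the rest of the paper.

\begin{lemma}\label{field}
Let $\Gt$ be a finitely generated group with a central element $z$, acting linearly over an algebraically closed field. Suppose that $z$ has an eigenvalue $\zeta$ of order $n$ and multiplicity $m$. Then $m$ is an integral linear combination of dimensions of irreducible $n$-modules of $\Gt$.
\end{lemma}

\begin{proof}
The generalized eigenspace of $\zeta$ is $\Gt$-invariant, and $z$ acts as the scalar $\zeta$ on each of its composition factors. It is enough to treat one such factor. Its matrix entries lie in a finitely generated ring $R$.

In characteristic zero, we embed $R$ into $\C$ and pass to composition factors again.

In characteristic $\ell>0$, the order $n$ is prime to $\ell$. Reducing modulo a maximal ideal of $R$ gives a representation of the same dimension over a finite field, in which $z$ is still a scalar of order $n$. Let $G$ be its finite image and $\varphi$ its Brauer character. There is $\xi\in\C^*$ of order $n$ such that $\varphi(zx)=\xi\varphi(x)$ for every $\ell$-regular $x\in G$.

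The decomposition map is surjective (\cite{Se}, section 16.1). Hence $\varphi=\sum a_\chi\chi$ on the $\ell$-regular elements, where $a_\chi\in\Z$ and $\chi$ runs over the irreducible complex characters of $G$. Apply the operator which sends a function $f$ to
\[ x\mapsto \frac1n\sum_{j=0}^{n-1}\xi^{-j}f(z^jx).\]
It fixes $\varphi$, it fixes those $\chi$ in which $z$ acts by $\xi$, and it kills the other $\chi$. Evaluation at the identity gives the claim.
\end{proof}

\subsection{The bundle and its Chern character}

Let $L$ be a complex line bundle over a connected CW complex or orbifold $\X$, and let $L^\times$ be the complement of its zero section. We write $\Gt=\pi_1(L^\times)$, and we distinguish the central element $z$ given by a loop in a fiber.

\begin{proposition}\label{bundle}
Let $W$ be an $n$-module of $\Gt$ of dimension $m>0$. There are a rational number $s$, with denominator $n$ in lowest terms, and a vector bundle $E$ of rank $m$ on $\X$, such that
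\[ \ch(E)=m\exp(s\,c_1(L))\in H^*(\X,\Q).\]
Assume further that $\X$ is the complement of a normal crossing divisor in a complex orbifold $\Xb$, and that $L$ is the restriction of a holomorphic line bundle on $\Xb$. Then $E$ extends to a vector bundle on $\Xb$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the flat bundle on $L^\times$ with monodromy $W$. For $t\in\C$, let $\Phi_t$ be the parallel transport along the paths $u\mapsto e^{2\pi i ut}x$, $0\leq u\leq 1$. This defines an action of $\C$ on $\mathcal W$ which preserves the flat structure. By hypothesis $\Phi_1$ is a scalar $e^{2\pi i s}$, where $s$ has denominator $n$. Therefore
\[ e^{2\pi i t}\cdot w= e^{-2\pi i st}\,\Phi_t(w)\]
is an action of $\C^*$ on $\mathcal W$ which covers the action on $L^\times$. We let $E$ be the quotient bundle on $\X$.

On $\mathcal W^{\otimes n}$ the maps $\Phi_t^{\otimes n}$ already define an action of $\C^*$, whose quotient is a flat bundle $F$ on $\X$. The action which defines $E^{\otimes n}$ differs from this one by the character $\lambda\mapsto\lambda^{-ns}$. Hence $E^{\otimes n}\cong F\otimes L^{ns}$. The rational Chern classes of a flat complex bundle vanish, so
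\[ \left(\ch(E)/m\right)^n=\exp(ns\,c_1(L)).\]
Among series of even classes with constant term $1$, the $n$-th root is unique. This gives the formula.

For the extension, take a small chart $U$ of $\Xb$ with a nowhere vanishing holomorphic section $\sigma$ of $L$. Away from the divisor, $\sigma$ identifies $E$ with the flat bundle $\sigma^*\mathcal W$. We extend the latter to $U$ by Deligne's canonical extension (\cite{D1}, II.5), with the real parts of the eigenvalues of the residues in $[0,1)$.

Any other such section is locally of the form $e^{2\pi i f}\sigma$, with $f$ holomorphic across the divisor. The two identifications of $E$ then differ by the flat isomorphism $\Phi_f$ multiplied by the holomorphic unit $e^{-2\pi i sf}$. Both factors extend to isomorphisms of the canonical extensions. The canonical extension is also compatible with changes of charts, so the local extensions glue.
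\end{proof}

Recall that $k!\,\ch_k$ is a polynomial in the Chern classes with integer coefficients. Thus Proposition \ref{bundle} shows that
\begin{equation}\label{newton}
 m\,s^k\,\langle c_1(L)^k,x\rangle\in\Z, \quad \mbox{for every } x\in H_{2k}(\X,\Z).
\end{equation}
To control the primes in Theorem \ref{main} we need a version of this on the compactification.

\begin{proposition}\label{test}
Let $\Xb$ be a connected smooth proper Deligne--Mumford stack over $\C$ with projective coarse space. Let $\partial$ be a normal crossing divisor, $\X=\Xb\setminus\partial$, and $L$ a line bundle on $\Xb$. Let $\tau$ be an integral cohomology class of $\Xb$ whose pull-back to the normalization of $\partial$ is rationally zero. Suppose that
\[ I=\int_{\Xb}c_1(L)^k\,\tau\neq 0.\]
Then there is a positive integer $C$ such that $n^k$ divides $C\dim W$, for every $n$ and every $n$-module $W$ of $\pi_1(L^\times|_{\X})$. Each prime factor of $C$ divides either the numerator of $I$ or the order of a stabilizer of $\Xb$.
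\end{proposition}

\begin{proof}
The integral cohomology of a compact orbifold is finitely generated in each degree. Hence there is a least positive integer $D$ such that the integrals over $\Xb$ of integral classes lie in $\frac1D\Z$.

Suppose that a prime $p$ divides the order of no stabilizer. Then $\Xb$ and its coarse space have the same cohomology with coefficients in $\Z_{(p)}$. The integral is the evaluation on the fundamental class of the coarse space, divided by the order of the generic stabilizer. So $p$ does not divide $D$.

Let $W$ have dimension $m$, and let $E$ be the bundle on $\Xb$ given by Proposition \ref{bundle}. The class
\[ \delta=k!\,\ch_k(E)-m\,s^kc_1(L)^k\]
restricts to zero in $H^*(\X,\Q)$. It is therefore a Gysin image from the normalization of $\partial$. This is (\cite{D2}, Corollaire 8.2.8), whose proof by weights applies to smooth proper stacks with rational coefficients. The projection formula gives $\int_{\Xb}\delta\,\tau=0$, and so
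\[ m\,s^kI=\int_{\Xb}k!\,\ch_k(E)\,\tau\in\frac1D\Z.\]
Since $s$ has denominator $n$, we can take for $C$ the product of $D$ and the numerator of $|I|$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{proj}}

Let $\Mb_{h,r}$ be the moduli stack of stable curves of genus $h$ with $r$ ordered marked points. We denote by $L_i$ the cotangent line at the $i$-th point, and we set $\psi_i=c_1(L_i)$. The Chern classes of the Hodge bundle $\mathbb E$ are denoted by $\lambda_j$, and we put $\tau_h=\lambda_h\lambda_{h-1}$ for $h\geq 1$.

We shall use the three triples below. In each case $\partial$ is the divisor of singular curves.
\[
\begin{array}{llll}
 & \Xb & L & \tau\\[3pt]
{\rm (a)}\quad & \Mb_{g-1,2} & L_1\otimes L_2 & \psi_1\tau_{g-1}\\[2pt]
{\rm (b)} & \Mb_{g_1,1}\times\Mb_{g_2,1},\quad g_1+g_2=g,\ g_i\geq 1\quad & L_1\boxtimes L_1\quad & \tau_{g_1}\times\tau_{g_2}\\[2pt]
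{\rm (c)} & \Mb_g & \det\mathbb E & \tau_g
\end{array}
\]

\begin{proposition}\label{three}
Let $g\geq 3$. Each of these triples satisfies the hypotheses of Proposition \ref{test} with $k=g-2$. All primes which divide the numerator of $I$, or the order of a stabilizer, are exceptional in genus $g$.
\end{proposition}

The proof is postponed to section \ref{numbers}. We define $C_g$ as the least common multiple of the finitely many constants which Proposition \ref{test} attaches to these triples.

\begin{proof}[Proof of Theorem \ref{main}]
Cut the surface along $\gamma$. The mapping class group $G$ of the resulting surface is $M_{g-1}^2$ if $\gamma$ is non-separating, and $M_{g_1}^1\times M_{g_2}^1$ otherwise. We use the triple (a) in the first case and (b) in the second.

The group $G$ is the orbifold fundamental group of the $(\C^*)^2$-bundle over $\X$ formed by the pairs of non-zero cotangent vectors at the two marked points. With a common orientation convention, the two circle factors of the fiber give the boundary twists $T_1$ and $T_2$. The tensor product of the two vectors maps this space onto $L^\times$, with fiber the antidiagonal $\C^*$. It follows that
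\[ \Gt=\pi_1(L^\times|_{\X})=G/\langle T_1T_2^{-1}\rangle,\]
and that $z$ is the common class of $T_1$ and $T_2$, up to inversion.

Gluing the boundary components back defines a homomorphism $\Gt\to M_g$ which sends $z$ to $T_\gamma^{\pm1}$. Pull $\rho$ back to the finitely generated group $\Gt$. By Lemma \ref{field}, $m$ is an integral combination of dimensions of $n$-modules of $\Gt$. By Propositions \ref{test} and \ref{three}, each of these dimensions becomes divisible by $n^{g-2}$ after multiplication by $C_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
For $g\geq 4$ the group $M_g$ is perfect, $H_2(M_g,\Z)=\Z$, and $\lambda_1$ generates $H^2(M_g,\Z)$ (see \cite{AC,KS}). So, for the triple (c), $\Gt$ is the universal central extension of $M_g$. A projective representation lifts to a linear representation of $\Gt$. The element $z$ acts by the value of the multiplier on a generator of $H_2(M_g,\Z)$, so this lift is an $n$-module. Propositions \ref{test} and \ref{three} now apply.
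\end{proof}

\section{Intersection numbers and proof of Proposition \ref{three}}\label{numbers}

\subsection{Vanishing on the boundary}

We recall the argument of \cite{Fa,BSZ}. Over the normalization of the divisor of curves with a non-separating node, the Hodge bundle has a quotient line bundle which is trivial up to a double cover. Hence $\lambda_h=0$ rationally there.

Over a divisor where the curve splits into parts of genera $h',h''\geq 1$, the Hodge bundle is a direct sum. Thus
\[ \tau_h=\lambda'_{h'}\lambda''_{h''}\left(\lambda'_{h'-1}\lambda''_{h''}+\lambda'_{h'}\lambda''_{h''-1}\right).\]
This vanishes, because the top Hodge class has square zero by Mumford's relation \cite{Mu}.

These remarks cover all boundary divisors in cases (b) and (c). In case (a) there is one more divisor, on which both marked points lie on a rational tail. That tail has exactly three special points, so $\psi_1$ vanishes on this divisor.

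\subsection{The integrals}

Set
\[ b_h=\frac{1}{2^{2h-1}(2h-1)!!}\cdot\frac{|B_{2h}|}{2h}.\]
We use the following evaluations, with the convention $(-1)!!=1$:
\begin{align}
\int_{\Mb_{h,1}}\psi_1^{h-1}\tau_h&=b_h,\label{one}\\
\int_{\Mb_{h,2}}\psi_1^{j}\psi_2^{h-j}\tau_h&=\frac{(2h-1)!!}{(2j-1)!!\,(2h-2j-1)!!}\;b_h,\qquad 0\leq j\leq h,\label{two}\\
\int_{\Mb_{g}}\kappa_1^{g-2}\tau_g&=\frac{2^{2g-5}\,((g-2)!)^2}{g-1}\;b_g.\label{kappa}
\end{align}
Formula (\ref{one}) is due to Faber \cite{Fa}. Formula (\ref{two}) is the two-point case of his intersection number conjecture, proved in \cite{LX,BS}; for $j\in\{0,h\}$ it follows from (\ref{one}) and the string equation. Formula (\ref{kappa}) is a consequence of the same conjecture, recorded in \cite{Fa}.

In case (a), put $h=g-1$. We have
\[ \binom hj\frac{(2h-1)!!}{(2j-1)!!\,(2h-2j-1)!!}=\binom{2h}{2j}.\]
By the symmetry between the two marked points and (\ref{two}),
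\[ I=\frac12\int_{\Mb_{h,2}}(\psi_1+\psi_2)^h\tau_h=\frac{b_h}2\sum_{j=0}^h\binom{2h}{2j}=2^{2h-2}\,b_h.\]

In case (b), only one term in the expansion of $c_1(L)^{g-2}$ has the right degree on both factors. By (\ref{one}),
\[ I=\binom{g-2}{g_1-1}\,b_{g_1}b_{g_2}.\]

In case (c), the class $12\lambda_1-\kappa_1$ is a boundary class \cite{Mu}, and so it is annihilated by $\tau_g$. By (\ref{kappa}),
\[ I=\frac{2^{2g-5}\,((g-2)!)^2}{12^{g-2}\,(g-1)}\;b_g.\]

In all three cases $I\neq 0$. Each prime factor of its numerator either is at most $g$ or divides the numerator of some $B_{2j}$ with $j\leq g$.

\subsection{The stabilizers}

The stabilizers of $\Mb_{1,1}$ have order $2$, $4$ or $6$. For $h\geq 2$ the forgetful map $\Mb_{h,r}\to\Mb_h$ is representable, so it suffices to consider unpointed curves.

The automorphism group of a stable curve of genus $h\geq 2$ acts faithfully on its generalized Jacobian (\cite{DM}, Theorem 1.13). It therefore acts faithfully on the first homology of this semi-abelian variety, which is a lattice of rank at most $2h$. An automorphism of prime order $p$ of such a lattice satisfies $p-1\leq 2h$. Since $h\leq g$ in all three cases, $p$ is exceptional in genus $g$.

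This ends the proof of Proposition \ref{three}. \qed

\section{Divisibility at all primes}

\subsection{Powers of the Euler class in the stable range}

We use Harer's stability theorem \cite{Ha}, in the range obtained by Boldsen \cite{Bo} and Randal-Williams \cite{RW} (see \cite{Wa}, Theorems 1.1 and 1.2). In the form needed here, it says that capping a boundary component with a disk induces an isomorphism
\[ H_j(M_h^r,\Z)\to H_j(M_h^{r-1},\Z),\qquad \mbox{for } r\geq 1 \mbox{ and } 3j\leq 2h.\]
The cycle constructed in the next proof also reflects the stable splitting of B\"odigheimer and Tillmann \cite{BT}.

\begin{proposition}\label{stable}
Let $h,r\geq 1$, and let $z\in M_h^r$ be the twist along one boundary component. The dimension of every $n$-module of $M_h^r$ is divisible by $n^{k(h)}$, where $k(h)=\lfloor (2h+3)/6\rfloor$.
\end{proposition}

\begin{proof}
The element $z$ is central and has infinite order. Put $\Gamma=M_h^r/\langle z\rangle$, and let $e\in H^2(\Gamma,\Z)$ be the Euler class of this central extension. Let $L$ be the line bundle on $\X=B\Gamma$ with $c_1(L)=e$. Then $L^\times$ is a classifying space for $M_h^r$.

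The capping homomorphism kills $z$, so it factors through $\Gamma$. By stability, $H_j(M_h^r,\Z)\to H_j(\Gamma,\Z)$ is injective for $3j\leq 2h$. Consider the Gysin sequence
\[ H_{j+1}(\Gamma,\Z)\xrightarrow{\ \cap\, e\ }H_{j-1}(\Gamma,\Z)\to H_j(M_h^r,\Z)\to H_j(\Gamma,\Z).\]
Its first arrow is surjective for $3j\leq 2h$.

Write $k=k(h)$, so that $3(2k-1)\leq 2h$. Applying the surjectivity for $j=1,3,\ldots,2k-1$, we find $x\in H_{2k}(\Gamma,\Z)$ with $\langle e^k,x\rangle=1$. The claim follows from (\ref{newton}).
\end{proof}

\subsection{Proofs of Theorem \ref{exact} and Corollary \ref{index}}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $G$ and $\Gt$ be as in the proof of Theorem \ref{main}. By Lemma \ref{field} it suffices to treat an irreducible $n$-module $W$ of $\Gt$. We regard it as a representation of $G$.

If $\gamma$ is non-separating, then $W$ is an $n$-module of $M_{g-1}^2$. Proposition \ref{stable} applies with the exponent
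\[ k(g-1)=\left\lfloor\frac{2g+1}6\right\rfloor=\left\lfloor \frac g3\right\rfloor.\]

If $\gamma$ is separating, then $W=W_1\otimes W_2$, where $W_i$ is an irreducible representation of $M_{g_i}^1$. Each boundary twist acts on $W$ as a scalar of order $n$, so each $W_i$ is an $n$-module. Hence $n^{k(g_1)+k(g_2)}$ divides $\dim W$. Finally,
\[ k(g_1)+k(g_2)\geq\left\lfloor\frac{(2g_1+3)+(2g_2+3)-5}{6}\right\rfloor=\left\lfloor\frac g3\right\rfloor. \qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
Consider the complex permutation representation on $M_g/H$. The multiplicity $m$ of $e^{2\pi i/n}$ as an eigenvalue of $T_\gamma$ is the number of cycles of $T_\gamma$ whose length is divisible by $n$. The trivial coset lies on such a cycle, so $m>0$. We have $[M_g:H]\geq nm$, and Theorems \ref{main} and \ref{exact} give the required lower bounds for $m$.
\end{proof}

\subsection{Zeros of the $S$-matrix and proof of Corollary \ref{smatrix}}

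We use the following properties of the modular functor of a modular category (see \cite{BK,Tu}). Let $V_h(b)$ be the space attached to the surface of genus $h\geq 1$ with two boundary components, labeled by $b$ and its dual. Its dimension is given by the Verlinde formula
\[ \dim V_h(b)=\sum_a|S_{ab}|^2f_a^{\,h},\]
where the $f_a$ are positive real numbers. A central extension of $M_h^2$, which does not depend on $b$, acts on $V_h(b)$. Its kernel acts by scalars which do not depend on $b$ either. Thus $V_h(b)\otimes V_h(0)^*$ is a linear representation of $M_h^2$, in which a boundary twist acts as the scalar $\theta_b^{\pm1}$.

Let $n$ be the order of $\theta_b$, which is finite by \cite{AM,Va}. By Proposition \ref{stable}, the integer
\[ u_h=\sum_{a,c}|S_{ab}|^2\,|S_{c0}|^2\,(f_af_c)^h\]
is divisible by $n^{k(h)}$ for every $h\geq 1$.

Let $\mu_1,\ldots,\mu_t$ be the distinct values of $f_af_c$, where $S_{ab}\neq 0$ and $c$ is arbitrary. Since $S_{c0}\neq 0$, we have $u_h=\sum_i\alpha_i\mu_i^h$ with every $\alpha_i>0$. Inverting a Vandermonde matrix expresses each $\mu_i^h$ as a linear combination of $u_h,\ldots,u_{h+t-1}$, with algebraic coefficients which do not depend on $h$.

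Take a number field which contains all these numbers, and let $v$ be any of its non-archimedean valuations. As $h$ tends to infinity we obtain
\[ h\,v(\mu_i)\geq k(h)\,v(n)-O(1).\]
Since $k(h)/h$ tends to $1/3$, it follows that $3v(\mu_i)\geq v(n)$. This holds for every $v$, so $\mu_i^3/n$ is an algebraic integer. \qed

\end{document}
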